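\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{conjA}[thmA]{Conjecture}
\newtheorem{probA}[thmA]{Problem}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Planar Graphs Have No Chromatic Roots Just Below 5}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P(G,q)$ denote the chromatic polynomial of a graph $G$. In 1946, Birkhoff and Lewis proved that $P(G,q)>0$ for every planar graph $G$ and every real $q\ge 5$, and they conjectured the same for $q\ge 4$. It has remained open whether $5$ can be replaced by any smaller number. We show that it can: for an explicit $\eps>0$, we have $P(G,q)>0$ whenever $G$ is planar and $q\ge 5-\eps$. The same holds for graphs with no $K_5$-minor, and for flow polynomials of bridgeless planar graphs. In place of a vertex of degree at most $5$, our proof deletes a larger set of vertices, which we call \emph{collapsible}. We show that such sets are reducible for real $q$ near $5$, and that every planar triangulation contains one of bounded size.
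\end{abstract}

\section{Introduction}

Fix a graph\footnote{Graphs are finite and simple. When we identify vertices, we discard parallel edges. If an operation creates a loop, then the result has chromatic polynomial $0$.} $G$. Its \emph{chromatic polynomial} $P(G,q)$ is the polynomial whose value at each positive integer $q$ is the number of proper $q$-colorings of $G$. Its zeros are the \emph{chromatic roots} of $G$. Birkhoff and Lewis extended the Five Color Theorem to a half-line, and proposed the same extension of the Four Color Theorem.

\begin{thmA}[\cite{BL}]\label{BL-thm}
If $G$ is planar, then $P(G,q)>0$ for all real $q\ge 5$.
\end{thmA}

\begin{conjA}[\cite{BL}]\label{BL-conj}
If $G$ is planar, then $P(G,q)>0$ for all real $q\ge 4$.
\end{conjA}

The number $4$ would be best possible, since Royle~\cite{Royle} found planar graphs with real chromatic roots tending to $4$ from below. But the conjecture has not been verified on any subinterval of $(4,5)$. Dong's survey~\cite[Sections 3 and 7]{Dong} records this, and singles out the following question.

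\begin{probA}\label{eps-prob}
Is there $\eps>0$ such that $P(G,q)>0$ for all planar $G$ and all $q\in(5-\eps,5)$?
\end{probA}

The obstacle is easy to describe. Deleting a vertex $v$ of degree $d$ expresses $P(G,q)$ as $(q-d)P(G-v,q)$ plus chromatic polynomials of smaller minors~\cite{Oxley,Thomassen,Woodall}. A planar graph may have minimum degree $5$, and then the first term is negative for every $q<5$. Kempe chains and list-coloring theorems do not apply directly, since for non-integer $q$ there are no colorings to work with.

Cranston, Li, Su, Wang, and Xu~\cite{CLSWX} met a dual obstacle when reconfiguring nowhere-zero flows. Contracting a shortest cycle works only when the group is large relative to the girth. So, building on Esperet et al.~\cite{EHLMNS}, they contract a larger subgraph instead. An edge count shows that this subgraph exists, and its flow-choosability shows that it is reducible. Our proof has a similar outline for chromatic polynomials, where short cycles become vertices of small degree and contraction becomes deletion. Our analogue of choosability is \emph{collapsibility} (Definition~\ref{collapse-def}), which still has content when $q$ is not an integer.

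\subsection*{Our Contributions}

We solve Problem~\ref{eps-prob}. Throughout, let $M:=10^{225}$ and $\eps:=20^{-M}$.

\begin{theorem}\label{main-thm}
If $G$ is a planar graph, then $P(G,q)>0$ for all real $q\ge 5-\eps$.
\end{theorem}

We make no effort to optimize $\eps$, and Conjecture~\ref{BL-conj} itself remains open. Most of our work goes into the following purely combinatorial statement.

\begin{theorem}\label{collapse-thm}
Every planar triangulation has a nonempty collapsible set of at most $M$ vertices.
\end{theorem}

In Section~\ref{reduce-sec}, we define collapsible sets and deduce Theorem~\ref{main-thm} from Theorem~\ref{collapse-thm}. In Section~\ref{hex-sec}, we show that a hexagon of the triangular lattice collapses once it loses a single edge to the outside. In Section~\ref{region-sec}, we prove a density bound for regions that contain no collapsible set. In Section~\ref{find-sec}, we find a region of bounded size that violates this bound.

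Several ingredients have close relatives in the literature. Identifying two neighbors of a $5$-vertex is a standard way to prove the Five Color Theorem~\cite{Kainen}. Our treatment of diamonds adapts the ``saving'' of a color in weak degeneracy~\cite{BLee}. Our potential $\rho$ is essentially the deficiency of Postle and Thomas~\cite{PT}, whose linear bound for critical graphs in a disk is the list-coloring analogue of Theorem~\ref{density-thm}. We cannot use their bound, because an intact piece of the triangular lattice contains no collapsible set, however large it is. Identifying vertices and then passing to a critical subgraph is a technique from~\cite{DKT,KY}. Our separator argument follows Lipton and Tarjan~\cite{LT}.

\section{Collapsible Sets Are Reducible}\label{reduce-sec}

We write $d(v)$ for the degree of $v$, and a \emph{$k$-vertex} is a vertex of degree $k$. A \emph{diamond} is a set of four $5$-vertices that induces $K_4-e$.

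\begin{definition}\label{collapse-def}
A \emph{move} in a planar graph $J$ is one of the following operations.
\begin{enumerate}[label=\textup{(C\arabic*)},nosep]
\item Identify nonadjacent vertices $a$ and $b$ such that $J+ab$ is planar.
\item Delete a vertex of degree at most $4$.
\item Delete a vertex $v$ of degree at most $5$, and identify two nonadjacent neighbors $a$ and $b$ of $v$. We denote this move by $(v;a,b)$.
\item Delete a diamond.
\end{enumerate}
A set $Z\subseteq V(G)$ is \emph{collapsible in $G$} if some sequence of moves transforms $G$ into $G-Z$, and no move in it deletes or identifies a vertex of $G-Z$.
\end{definition}

Every move preserves planarity. Note that each vertex created by an identification must later be deleted.

\begin{lem}\label{mono-lem}
Let $Z$ be collapsible in $G$.
\begin{enumerate}[label=\textup{(\arabic*)},nosep]
\item If $Z'$ is collapsible in $G-Z$, then $Z\cup Z'$ is collapsible in $G$.
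\item If $G'$ is a subgraph of $G$, then $Z\cap V(G')$ is collapsible in $G'$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), we concatenate the sequences. For (2), we imitate the sequence for $Z$, keeping the current graph $J'$ a subgraph of the current graph $J$. This is immediate for (C1) and (C2). Suppose that $(v;a,b)$ is not available in $J'$. Now $v$, if present, has degree at most $4$, so we delete it. If $a$ and $b$ are both present, then we identify them by (C1). Finally, if a diamond of $J$ is missing a vertex or an incident edge in $J'$, then we can delete its remaining vertices one at a time by (C2).
\end{proof}

We fix $q$ and write $P(J)$ for $P(J,q)$. The next identity is well known~\cite{Oxley,Thomassen,Woodall}.

\begin{lem}\label{expand-lem}
Let $v$ be a vertex of $J$ with neighbors $w_1,\ldots,w_d$. For $i<j$, form $J_{ij}$ from $J-v$ by joining $w_j$ to $w_1,\ldots,w_{i-1}$ and then identifying $w_j$ with $w_i$. Each $J_{ij}$ is a minor of $J$ or has a loop, and
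\[P(J)=(q-d)P(J-v)+\sum_{i<j}P(J_{ij}).\]
\end{lem}
\begin{proof}
We get $J_{ij}$ by contracting $vw_j$ and $vw_i$, after deleting the unwanted edges at $v$. It suffices to prove the identity for positive integers $q$. A coloring of $J-v$ has $q-d+r$ extensions, where $r$ is the number of $j$ such that the color of $w_j$ appears earlier in the list. And $P(J_{ij})$ counts the colorings in which this color first appears on $w_i$.
\end{proof}

\begin{lem}[Reducibility Lemma]\label{reduce-lem}
Fix $q\in[5-\eps,5]$ and a planar triangulation $G$. Suppose that $P(J)>0$ for every planar graph $J$ with fewer vertices than $G$. If $G$ has a collapsible set $Z$ with $1\le|Z|\le M$, then $P(G)>0$.
\end{lem}
\begin{proof}
Let $k:=|Z|$. Consider a move in the sequence for $Z$, taking $J$ to $J'$. We claim that
\begin{equation}\label{move-eq}
P(J)\ge 2^{|V(J')|-|V(J)|}P(J')-\eps\,5^kP(G-Z).
\end{equation}
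By deletion--contraction, deleting an edge from a planar graph with fewer vertices than $G$ does not decrease $P$. So, for each vertex $v$ of $J$ that is not in $G-Z$, we have $0<P(J-v)\le 5^kP(G-Z)$.

A move (C1) cannot come first, since $G$ is a triangulation. So for such a move, $P(J)=P(J+ab)+P(J')\ge P(J')$. For (C2), Lemma~\ref{expand-lem} gives $P(J)\ge P(J')/2$. For (C3), we list $a$ and $b$ first, and the lemma gives $P(J)\ge P(J')-\eps P(J-v)$.

For (C4), let the diamond be $\{x,y,u,u'\}$, with $x$ and $y$ nonadjacent. Let $z_1,z_2,z_3$ be the neighbors of $x$ in $J'$, and let $s_1,s_2$ be those of $u$. We apply Lemma~\ref{expand-lem} to $x$, with the order $z_1,z_2,z_3,u,u'$, and discard the terms with $j=5$. From each of the six remaining graphs $J_{ij}$ we delete $u'$ and then $y$. Each has degree at most $4$ when deleted, so we lose a factor of at most $4$. When $j\le3$ we also delete $u$, which now has degree at most $2$, and we lose nothing. Thus $P(J)\ge\Sigma/4-\eps P(J-x)$, where $\Sigma$ is the sum of the six resulting chromatic polynomials.

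Given a coloring of $J'$, let $A$ be the set of colors on $z_1,z_2,z_3$ and let $B$ be the set on $s_1,s_2$. For integer $q$, the polynomial $\Sigma$ is the sum, over all colorings of $J'$, of
\[(3-|A|)+|A\setminus B|=1+(2-|B|)+|B\setminus A|.\]
So $\Sigma=P(J')+P(J^0)+P(J^1)+P(J^2)$. Here $J^0$ comes from $J'$ by identifying $s_1$ and $s_2$, while $J^1$ comes from joining $s_1$ to $z_1,z_2,z_3$, and $J^2$ from joining $s_2$ to $z_1,z_2,z_3,s_1$. Each of these has a loop or is a minor of $J$, formed by contracting edges at $u$. Hence $\Sigma\ge P(J')$, which proves~\eqref{move-eq}.

The sequence has at most $k$ moves. So \eqref{move-eq} gives $P(G)\ge(2^{-k}-\eps k5^k)P(G-Z)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}, assuming Theorem~\ref{collapse-thm}]
By Theorem~\ref{BL-thm}, we assume that $q\le5$. Let $G$ be a counterexample with fewest vertices and, subject to this, with most edges. Clearly $|V(G)|\ge4$. If $G+ab$ is planar for nonadjacent $a$ and $b$, then $P(G)=P(G+ab)+P(G/ab)>0$. So $G$ is a triangulation, and we are done by Theorem~\ref{collapse-thm} and Lemma~\ref{reduce-lem}.
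\end{proof}

\begin{cor}
Fix $q\ge5-\eps$. The flow polynomial of each bridgeless planar graph is positive at $q$, and so is the chromatic polynomial of each graph with no $K_5$-minor.
\end{cor}
\begin{proof}
The first statement follows by planar duality. For the second, a counterexample chosen as above is edge-maximal with no $K_5$-minor. By Wagner's Theorem~\cite{Wagner}, it is planar, or is the cubic graph $V_8$, or arises by pasting two smaller graphs along some $K_j$ with $j\le3$. These cases are excluded, respectively, by Theorem~\ref{main-thm}, by Lemma~\ref{expand-lem}, and by the identity $P(G)=P(G_1)P(G_2)/P(K_j)$.
\end{proof}

\section{Collapsing a Damaged Hexagon}\label{hex-sec}

A vertex is \emph{flat} if it has degree $6$ and its neighbors span a $6$-cycle, called its \emph{link}. No move applies inside a large flat part of a triangulation. In this section, we show that such a part disappears entirely once its edge is disturbed.

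We view the triangular lattice as $\mathbb{Z}^2$, with points adjacent when they differ by $\pm(1,0)$, $\pm(0,1)$, or $\pm(1,1)$. Let $H$ be its ball of radius $3$, drawn below with $xy$ standing for $(x,y)$.
\[
\begin{gathered}
36\quad46\quad56\quad66\\
25\quad35\quad45\quad55\quad65\\
14\quad24\quad34\quad44\quad54\quad64\\
03\quad13\quad23\quad33\quad43\quad53\quad63\\
02\quad12\quad22\quad32\quad42\quad52\\
01\quad11\quad21\quad31\quad41\\
00\quad10\quad20\quad30
\end{gathered}
\]
This graph has $37$ vertices and $90$ edges. Its \emph{rim} is the outer $18$-cycle, and its six \emph{tips} are its $3$-vertices. A \emph{hexagon} in $G$ is an induced copy of $H$ whose vertices are all flat in $G$.

\begin{lem}[Hexagon Lemma]\label{hex-lem}
Let $J$ be a planar graph.
\begin{enumerate}[label=\textup{(\arabic*)},nosep]
\item Suppose that $H$ is an induced subgraph of $J$, with all degrees in $J$ at most $6$. If some vertex of $H$ has degree at most $5$ in $J$, then $V(H)$ is collapsible.
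\item Let $a$ and $x$ be consecutive on the rim. Suppose that $H-a$ is an induced subgraph of $J$, with all degrees in $J$ at most $6$. If $d(x)\le4$, or if $d(x)\le5$ and $x$ is not a tip, then $V(H)-a$ is collapsible.
\item A hexagon of $J$ contains no nonempty collapsible set.
\end{enumerate}
\end{lem}
\begin{proof}
By symmetry, (2) consists of cases (b), (c), and (d) below. In (1), the vertex of small degree is on the rim. If it is a tip, then we are in case (a). Otherwise we use case (b), and afterward delete $00$.

Let $T$ denote the list $24,13,14,03,02,35,25,45,36,46,56,55,66,65$. Each line below is a sequence of moves. A single label stands for (C2), and we skip vertices that are already gone.
\begin{center}\small
\begin{tabular}{llp{10.2cm}}
\toprule
(a) & $H$, $d(00)\le5$ & $(00;10,01)$, 11, $(22;21,33)$, 32, 12, 23, 13, 24, 34, $T$, 44, 54, 64, 43, 53, 63, 42, 52, 31, 41, 30, 20\\
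(b) & $H-00$, $d(10)\le5$ & $(10;20,11)$, 21, $(32;31,43)$, 42, 22, 33, 23, 34, $T$, 12, 01, 44, 54, 64, 53, 63, 52, 41\\
(c) & $H-10$, $d(20)\le5$ & $(20;30,21)$, 31, $(42;41,53)$, 52, 32, 43, 33, 22, 23, 34, $T$, 12, 11, 01, 00, 44, 54, 64, 63\\
(d) & $H-10$, $d(00)\le4$ & 00, $(11;21,12)$, 22, $(33;32,44)$, 43, 23, 34, $T$, 01, 54, 64, 53, 63, 42, 52, 41, 31, 30, 20\\
\bottomrule
\end{tabular}
\end{center}
Each move (C3) takes place at a vertex that has degree at most $5$ by hypothesis, or that has lost a neighbor. The vertex deleted just after it is adjacent to all three vertices of the move, so has degree at most $4$. Every other deleted vertex, apart from $00$ in (d), has already lost two neighbors.

What remains is the two vertices created by identification, together with $30$ in case (b). The second new vertex has degree at most $3$, so we delete it. In (b) we then delete $30$. Now the first new vertex has degree at most $4$, and we delete it too.

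For (3), let $Q$ be a hexagon. All its vertices have degree $6$, so a first move within $Q$ must identify nonadjacent $x,x'\in Q$ by (C1). But $Q-N[x]$ is connected, contains $x'$, and has at least three neighbors on the link of $x$. So $J+xx'$ has a $K_5$-minor.
\end{proof}

\section{The Density of Critical Regions}\label{region-sec}

Fix a planar graph $G$ and a set $X\subseteq V(G)$. Let $N(X)$ be the set of vertices outside $X$ that have a neighbor in $X$. For $v\in X$, let $h(v)$ be the number of neighbors of $v$ outside $X$. Let $e(X)$ be the number of edges with at least one end in $X$, let $n_5(X)$ be the number of $5$-vertices in $X$, and let
\[\rho(X):=e(X)-3|X|,\qquad \kappa(X):=\sum_{v\in X}(6-d(v)).\]

The set $X$ is \emph{critical} if no nonempty subset of $X$ is collapsible in $G$. So every vertex of a critical set has degree at least $5$, and every subset of a critical set is critical. The set $X$ is a \emph{region} if $N(X)$ lies in a single component of $G-X$. It is \emph{tiny} if it is a single $6$-vertex, or a clique of one, two, or three $5$-vertices. A single $5$-vertex has $\rho=2$, and the other tiny sets have $\rho=3$.

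Embed $G$ in the sphere, and let $X$ be a connected region. The \emph{outer} face of $G[X]$ is the face containing $N(X)$, chosen arbitrarily if $N(X)=\emptyset$. The other faces are \emph{inner}. Let $o(v)$ be the number of corners of the outer face at $v$, with $o(v):=0$ if $|X|=1$. Euler's formula gives
\begin{equation}\label{euler-eq}
\rho(X)-3=\sum_{v\in X}\bigl(d(v)-6+o(v)\bigr)+\sum_{f\text{ inner}}(|f|-3).
\end{equation}

We want to bound $n_5(X)$ by a multiple of $\rho(X)$, without counting the part of the boundary that runs through flat territory. So we equip $X$ with a family $\Q$ of hexagons contained in $X$, possibly empty, and call their union the \emph{zone}. Let $\sigma(X)$ be the number of zone vertices $v$ with $h(v)\ge1$. Let $w(X)$ be the number of $5$-vertices in $X$ with no neighbor in the zone. The \emph{excess} of $X$ is
\[\ex(X):=\rho(X)-3-\sigma(X).\]

\begin{theorem}\label{density-thm}
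Let $X$ be a nonempty critical region that is not tiny, equipped with a family $\Q$. Now $w(X)\le336\ex(X)$. Moreover, if $\Q=\emptyset$, then $\ex(X)\ge1$.
\end{theorem}

We first derive the consequences that we need, and then prove the theorem in Sections~\ref{split-sec} and~\ref{discharge-sec}.

\subsection{Consequences for Triangulations}

A \emph{patch} in a triangulation $G$ is a nonempty proper subset $X$ of $V(G)$ such that $G[X]$ and $G-X$ are both connected. Each patch is a region. Its inner faces are triangles, and each of its outer corners contains an edge leaving $X$.

\begin{cor}\label{patch-cor}
Let $X$ be a critical patch in a planar triangulation.
\begin{enumerate}[label=\textup{(\arabic*)},nosep]
\item If $X$ is equipped with a family whose zone $Z$ is adjacent to no $5$-vertex, then
\[-\kappa(X)+\sum_{v\in X\setminus Z}h(v)\ge n_5(X)/336.\]
\item If $\kappa(X)>0$, and all vertices within distance $2$ of $N(X)$ have degree $6$, then $\rho(X)\ge5$.
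\end{enumerate}
\end{cor}
\begin{proof}
(1) This is clear if $X$ is a clique of $5$-vertices. For all other $X$, we prove by induction the stronger inequality with $o(v)$ in place of $h(v)$. If $o(x)\le1$ for all $x\in Z$, then its left side is $\ex(X)$ by~\eqref{euler-eq}. So we are done by Theorem~\ref{density-thm}, or $X$ is a single $6$-vertex and both sides are $0$.

Suppose instead that $o(x)\ge2$ for some $x\in Z$. The neighbors of $x$ outside its hexagon are consecutive, and there are at most three. So there are exactly three, and only the middle one $x'$ is in $X$. Thus $xx'$ has the outer face on both sides, and is a bridge of $G[X]$. Removing it splits $X$ into two patches, and each hexagon lies in one of them. Neither patch is a clique of $5$-vertices, and no value $o(v)$ increases. We add the two inequalities.

(2) We use Wernicke's count~\cite{Wernicke}. Suppose that each $5$-vertex in $X$ has only neighbors of degree at least $7$. Each such neighbor $y$ has at most $\lfloor d(y)/2\rfloor$ neighbors of degree $5$. Sending $1/5$ to each of them shows that $\kappa(X)\le0$, a contradiction. So some $5$-vertex $v\in X$ has a neighbor $y$ of degree at most $6$.

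If $d(y)=6$, then let $a$ and $b$ flank $y$ around $v$. If $d(y)=5$, then let $a,c,b$ be three consecutive neighbors of $v$ other than $y$. By Lemma~\ref{triangle-lem} below, $a$ and $b$ are nonadjacent. So $(v;a,b)$ is a useful move with $h(a)=h(b)=0$, and Lemma~\ref{split-lem} with $\Q=\emptyset$ gives $\ex(X)\ge2$.
\end{proof}

\subsection{Splitting a Region}\label{split-sec}

Throughout this subsection, $X$ is a critical region equipped with a family $\Q$. We assume that Theorem~\ref{density-thm} holds, in all planar graphs, for all regions with fewer than $|X|$ vertices. (Once the theorem is proved, this assumption is automatic.) So each smaller nonempty critical region $Z$ has $\rho(Z)\ge2$. And unless $Z$ is a single $5$-vertex,
\begin{equation}\label{weak-eq}
\ex(Z)\ge0\qquad\text{and}\qquad w(Z)\le336\ex(Z)+3.
\end{equation}

\begin{lem}\label{triangle-lem}
Every triangle in $G[X]$ has a side that contains no vertex of $X\cup N(X)$. Hence $G[X]$ contains no $K_4$, and each of its edges is in at most two of its triangles.
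\end{lem}
\begin{proof}
Since $X$ is a region, one side contains no vertex of $N(X)$. The vertices of $X$ on this side form a critical region $Z$ with $\rho(Z)\le0$. So $Z$ is empty. In a $K_4$, the set $N(X)$ lies in one of the four faces, and the triangle bounding this face violates what we just proved. The last statement holds because an edge has only two sides.
\end{proof}

In particular, if a flat vertex of $X$ has two adjacent neighbors in $X$, then they are consecutive on its link. So let $x$ be on the rim of a hexagon $Q\in\Q$. Its neighbors outside $Q$ form a path, whose ends are adjacent to the two rim neighbors of $x$. This path has three vertices if $x$ is a tip, and otherwise has two.

\begin{definition}
Let $v\in X$ be a $5$-vertex with nonadjacent neighbors $a,b\in X$. The move $(v;a,b)$ is \emph{useful} if $a$ and $b$ have a common neighbor $c\ne v$ such that either
\begin{enumerate}[nosep]
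\item[$(\alpha)$] $c\in X$, and $c$ is a $6$-vertex adjacent to $v$; or
\item[$(\beta)$] $v$ has no neighbor in the zone, and is adjacent to a $5$-vertex $y\in X\setminus\{a,b,c\}$.
\end{enumerate}
\end{definition}

\begin{lem}\label{wrap-lem}
If $(v;a,b)$ is useful, then no hexagon in $\Q$ contains both $a$ and $b$.
\end{lem}
\begin{proof}
Suppose that $a,b\in Q\in\Q$. So $(\alpha)$ holds. Since $v\notin Q$, both $a$ and $b$ are on the rim. If $c\in Q$, then $a$ and $b$ are the rim neighbors of $c$. The link of $c$ then contains the path $avb$ and also an $a,b$-path in $Q$ of length at most $3$, which is impossible. So $c\notin Q$.

Let $R$ and $R'$ be the two $a,b$-paths in the rim. The rim and the five edges $av,vb,ac,cb,vc$ cut the outside of $Q$ into the triangles $avc$ and $bvc$ and two more faces. One of these is bounded by $R$ and $ax'b$, and the other by $R'$ and $axb$, where $\{x,x'\}=\{v,c\}$. By Lemma~\ref{triangle-lem} and symmetry, we assume that $N(X)$ lies in the latter face. Let $K$ be the cycle formed by $R$ and $axb$, and let $Z$ be the set of vertices of $X$ on the same side of $K$ as $x'$. The links of the vertices of $R'$ show that $N(Q\cup Z)$ induces a connected graph. So $Q\cup Z$ is a critical region, and it is smaller than $X$ because it omits $x$.

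Let $r$ be the length of $R$. We count the edges meeting $Q\cup Z$. There are $90$ in $Q$, at most $3|Z|+r-1$ strictly inside $K$, and the two edges $ax$ and $bx$. Of the $42$ edges leaving $Q$, we have already counted at least $2(r-1)+4$. Hence
\[\rho(Q\cup Z)\le 90+(3|Z|+r-1)+2+(40-2r)-3(37+|Z|)=20-r.\]
With the family $\{Q\}$, all $19-r$ vertices of $R'$ contribute to $\sigma$. So $\ex(Q\cup Z)\le-2$, which contradicts~\eqref{weak-eq}.
\end{proof}

\begin{lem}[Splitting Lemma]\label{split-lem}
If $(v;a,b)$ is a useful move, then one of the following holds.
\begin{enumerate}[label=\textup{(\arabic*)},nosep]
\item $w(X)\le336\ex(X)$, and $\ex(X)\ge2$ if $\Q=\emptyset$.
\item $h(a)+h(b)\ge5$.
\item $h(a)+h(b)\ge3$, and outside the zone $X$ has either a vertex with $h\ge4$ or two adjacent vertices with $h\ge3$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $G_1$ be the result of the move, let $m$ be the new vertex, and let $X_1$ be the image of $X-v$. Let $D$ be a maximal subset of $X_1$ that is collapsible in $G_1$. If $m\in D$, then $(D-m)\cup\{v,a,b\}$ is collapsible in $G$. So $m\notin D$. Let
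\[G_2:=G_1-D,\qquad X_2:=X_1\setminus D,\qquad Y:=D\cup\{v\}.\]
By Lemma~\ref{mono-lem}(1), the set $X_2$ is a critical region in $G_2$. In particular, $D$ contains every vertex of $X_1-m$ with degree at most $4$ in $G_1$. So $c\in D$ in case $(\alpha)$, and $y\in D$ in case $(\beta)$.

\medskip\noindent\textbf{Claim.}
Each $Q\in\Q$ is either contained in $Y\cup\{a,b\}$, or is disjoint from this set and is a hexagon of $G_2$.

\medskip\noindent\emph{Proof of the claim.}
Let $G':=G_1-(D\setminus Q)$. If $Q\setminus\{a,b\}$ is collapsible in $G'$, then it lies in $D$, by Lemma~\ref{mono-lem}(2) and the criticality of $X_2$.

First suppose that $a,b\notin Q$. If some vertex of $Q$ has degree at most $5$ in $G'$, then we are done by Lemma~\ref{hex-lem}(1). Otherwise $Q$ is a hexagon of $G'$. Since $D\cap Q$ is collapsible in $G'$, Lemma~\ref{hex-lem}(3) gives $D\cap Q=\emptyset$. Thus $G'=G_2$, as needed.

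Now suppose that $a\in Q$. So $(\alpha)$ holds, and $b\notin Q$ by Lemma~\ref{wrap-lem}. If $c\in Q$, then $c$ is a rim neighbor of $a$ with degree at most $4$ in $G'$. If $c\notin Q$, then $v$ and $c$ are consecutive on the path of neighbors of $a$ outside $Q$, and both are absent from $G'$. When $a$ is a tip, one of them is an end of this path. When $a$ is not a tip, they are its two ends. Either way, some rim neighbor of $a$ that is not a tip has degree at most $5$ in $G'$. In all cases, Lemma~\ref{hex-lem}(2) applies. \hfill$\lozenge$

\medskip
If $X_2=\{m\}$, then (2) holds, since $m$ has degree at least $5$. If $X_2$ is tiny and has two or three vertices, then these have degree $5$ in $G_2$. By the claim, those other than $m$ are outside the zone, and so (3) holds. From now on, we assume that $|X_2|\ge2$ and that $X_2$ is not tiny.

Form $Y^+$ from $Y$ by adding each of $a$ and $b$ that has at most three neighbors outside $Y$. So $\rho(Y^+)\le\rho(Y)$ and $|Y^+|<|X|$. We check that $Y^+$ is a region of $G$. Each component of $G_2[X_2-m]$ has a neighbor in $N(X)$, since otherwise it is a critical region with at most one outside neighbor, and so has $\rho<0$. And if $a$ or $b$ is not in $Y^+$, then it has a neighbor in $N(X)\cup(X_2-m)$. Thus all of $X\setminus Y^+$ is joined to $N(X)$ in $G-Y^+$.

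A rim vertex has at least three neighbors in its hexagon. So, by the claim, each member of $\Q$ lies in $Y^+$ or is a hexagon in $X_2$. We equip the two regions accordingly, which gives $\sigma(X)\le\sigma(X_2)+\sigma(Y^+)$. Let $k$ be the number of common neighbors of $a$ and $b$ outside $Y$. Now $e(X)=e(X_2)+e(Y)+k$, where $e(X_2)$ is computed in $G_2$, and $|X|=|X_2|+|Y|+1$. Hence
\begin{equation}\label{split-eq}
\ex(X)\ge\ex(X_2)+\ex(Y^+)+k.
\end{equation}
Each $5$-vertex of $X$ outside $Y\cup\{a,b\}$ is still a $5$-vertex in $G_2$. So each vertex counted by $w(X)$ is counted by $w(X_2)$ or $w(Y^+)$, except possibly $a$ and $b$.

Suppose that $c\in Y$. If $a$ or $b$ is a $5$-vertex, then it lies in $Y^+$, because it is adjacent to $v$ and $c$. So $w(X)\le w(X_2)+w(Y^+)$. Also, $Y^+$ is not tiny. In case $(\alpha)$, this holds because it contains $v$ and the $6$-vertex $c$. In case $(\beta)$, a clique containing $v,c,y$ would put the edge $vc$ in three triangles. Now (1) follows from~\eqref{split-eq} and Theorem~\ref{density-thm} for $X_2$ and $Y^+$.

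Suppose instead that $c\notin Y$. So $k\ge1$, case $(\beta)$ holds, and $Y^+$ contains $v$ and $y$. By~\eqref{weak-eq} and~\eqref{split-eq}, we have $w(X)\le336(\ex(X)-1)+5$ and $\ex(X)\ge\ex(X_2)+1$. Again (1) follows.
\end{proof}

\subsection{Discharging}\label{discharge-sec}

\begin{proof}[Proof of Theorem~\ref{density-thm}]
Let $X$ be a counterexample with fewest vertices. So Section~\ref{split-sec} applies.

Suppose that $X$ is the union of nonempty sets $X'$ and $X''$ with no edges between them. Both are regions, and $\ex(X)=\ex(X')+\ex(X'')+3$. Each of the two excesses is at least $-1$. So~\eqref{weak-eq} gives $\ex(X)\ge1$ and $w(X)\le336(\ex(X)-1)+6$, a contradiction. Thus $G[X]$ is connected.

Suppose that $|X|\le4$, so $\Q=\emptyset$. We have $\rho(X)\ge2|X|-|E(G[X])|$, with equality only if all degrees are $5$. If $\rho(X)\le3$, then $X$ is tiny, is a diamond, or induces $K_4$. These are all excluded, so $\ex(X)\ge1$ and the theorem holds. Thus $|X|\ge5$.

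Call a $5$-vertex $x\in X$ with $h(x)=3$ an \emph{ear}. Both its edges in $G[X]$ are on the outer face. If $x$ is outside the zone and $h(x)\ge3$, then $X-x$ is a critical region that is not tiny, and $\ex(X)\ge\ex(X-x)+h(x)-3$. By minimality, $x$ must be an ear. If ears $x$ and $y$ are adjacent, then $\ex(X)\ge\ex(X-x-y)+1$, and~\eqref{weak-eq} gives a contradiction. So outcome (3) of Lemma~\ref{split-lem} never occurs. A zone vertex with a neighbor in $X$ outside its hexagon has $h\le2$. Hence outcome (2) gives the following.
\begin{equation}\label{safe-eq}
\text{In each useful move $(v;a,b)$, one of $a,b$ is an ear and the other has $h\ge2$.}
\end{equation}

Give each vertex $v\in X$ the charge $d(v)-6+o(v)$, reduced by $1$ if $v$ is counted by $\sigma(X)$. Give each inner face $f$ the charge $|f|-3$. By~\eqref{euler-eq}, the total charge is $\ex(X)$. Call $v$ \emph{interior} if $o(v)=0$. Only interior $5$-vertices have negative charge, namely $-1$. An inner face is \emph{big} if it has length at least $4$. We use three rules.
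\begin{enumerate}[label=(D\arabic*),nosep]
\item Each big face shares its charge equally among its corners. A vertex of degree at least $6$ passes half of each such share to each of its two neighbors at that corner that is a $5$-vertex.
\item For each inner triangle $vxy$ with $d(v)=5$, $d(x)\ge7$, and $d(y)\ge6$, the vertex $x$ sends $1/8$ to $v$.
\item Each vertex with degree at least $6$ and initial charge at least $1$ sends $1/56$ to each adjacent $5$-vertex in $X$.
\end{enumerate}
A vertex of degree $d\ge7$ spends at most $d/8+d/56\le d-6$ of its own charge. So all faces, and all vertices of degree at least $6$, finish nonnegative. The same is true of $5$-vertices that are not interior, since they send nothing. Call a $5$-vertex \emph{happy} if it finishes with at least $1/56$.

\medskip\noindent\emph{Each interior $5$-vertex $v$ is happy.}
No neighbor of $v$ is an ear, so by~\eqref{safe-eq} there is no useful move at $v$. Let $v_1,\ldots,v_5$ be the neighbors of $v$ in cyclic order, and let $F$ be the set of those with degree $5$. By Lemma~\ref{triangle-lem}, two neighbors are adjacent only if they lie on a triangular face with $v$. By $(\alpha)$, a neighbor lying between two triangles at $v$ does not have degree $6$. In particular, $v$ has no neighbor in the zone. So $(\beta)$ gives two more facts. If $v_i$ lies between two triangles, then $F\subseteq\{v_{i-1},v_i,v_{i+1}\}$. And if $v_i$ and $v_{i+1}$ lie on a $4$-face with $v$, then $F\subseteq\{v_i,v_{i+1}\}$.

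Consider a big face at $v$, and suppose that $t$ of the two neighbors of $v$ on it are not in $F$. By (D1), it gives $v$ at least $1/4+t/8$, and at least $2/5+t/5$ if it has length at least $5$. We check that $v$ receives at least $1+1/56$.
\begin{itemize}[nosep]
\item \emph{No big face.} Now $F=\emptyset$ and all neighbors have degree at least $7$. So $v$ receives $10/8$ by (D2).
\item \emph{One big face, between $v_5$ and $v_1$.} Now $F\subseteq\{v_3\}$, and $v_2,v_4$ have degree at least $7$. If $F=\emptyset$, then $v$ receives at least $1/2+6/8$. Otherwise the big face is not a $4$-face, and $v$ receives at least $4/5+2/8$.
\item \emph{Two big faces, on both sides of $v_5$.} Now $F\subseteq\{v_2,v_3\}$, so $t=2$ for both faces. If one has length at least $5$, then $v$ receives at least $1/2+4/5$. Otherwise $F=\emptyset$, and $v$ receives at least $1/2+1/2+2/8$.
\item \emph{Two big faces, between $v_3,v_4$ and between $v_5,v_1$.} Now $v_4,v_5\notin F$. If neither is a $4$-face, then $v$ receives at least $6/5$. If, say, the first is a $4$-face, then $F\subseteq\{v_3\}$ and $d(v_2)\ge7$. So $v$ receives at least $3/8+1/2+1/8+1/56$.
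\item \emph{At least three big faces.} If none is a $4$-face, then $v$ receives at least $6/5$. So suppose that a $4$-face lies between $v_1$ and $v_2$. Every other big face has $t\ge1$. If one of them has length at least $5$, then $v$ receives at least $1/4+3/8+3/5$. Otherwise a second $4$-face forces $|F|\le1$, and $v$ receives at least $9/8$.
\end{itemize}

\medskip\noindent\emph{Each vertex $v$ counted by $w(X)$ is happy or has a happy neighbor.}
Suppose that $v$ is not happy. So $o(v)=1$, and $v$ is on no big face. Thus its neighbors in $X$ form a path $v_1\cdots v_j$ with $j\ge2$. None is in the zone, so by (D3) each is a $5$-vertex or an interior $6$-vertex. The ends are not interior. If some $v_i$ is an interior $6$-vertex, then $(v;v_{i-1},v_{i+1})$ violates~\eqref{safe-eq}. So all $v_i$ are $5$-vertices. Since $X$ has no diamond, $j=2$ and $v$ is an ear.

Suppose that $v_1$ and $v_2$ are not happy either. Each then has $o=1$ and is on no big face. They are not ears, so the edge $v_1v_2$ is on a second inner triangle $v_1v_2u$. Since $X$ has no diamond and $u$ sends nothing by (D3), we have $d(u)=6$ and $o(u)\le1$. If $uv_1$ and $uv_2$ are both on the outer face, then $|X|=4$. So by symmetry, $uv_1$ is on a second inner triangle $uv_1u'$. The move $(v_1;v_2,u')$ is useful, so by~\eqref{safe-eq} the vertex $u'$ is an ear and $h(v_2)\ge2$. Now the outer face is bounded by $vv_1u'uv_2$, and $|X|=5$. But then $u$ is a $6$-vertex outside the zone with $h(u)=3$, which we excluded above.

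\medskip
All final charges are nonnegative, so there are at most $56\ex(X)$ happy vertices. Each has five neighbors, and hence $w(X)\le336\ex(X)$. Finally, let $\Q=\emptyset$. If $X$ has a $5$-vertex, then $\ex(X)>0$ by what we just proved. If not, then $\ex(X)>0$ directly from~\eqref{euler-eq}. So $X$ is not a counterexample.
\end{proof}

\section{Finding a Small Collapsible Set}\label{find-sec}

In this section, we prove Theorem~\ref{collapse-thm}. Suppose that $G$ is a plane triangulation with no nonempty collapsible set of at most $M$ vertices. So $G$ has minimum degree at least $5$, and every set of at most $M$ vertices is critical. Our plan is to cut the part of $G$ near its non-flat vertices into small patches, and to show that one of them violates Corollary~\ref{patch-cor}.

\subsection{Choosing a Patch}

A \emph{defect} is a vertex whose degree is not $6$. Let $\ell(v)$ be the distance from $v$ to the nearest defect, and let
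\[U:=\{v:\ell(v)\le9\},\qquad L:=10^{18},\qquad u_0:=144L^3.\]
Every set $X$ satisfies $\rho(X)\le3|N(X)|$, by planarity. If $G-X$ is nonempty and connected, then each component of $G[X]$ is a patch. A patch $X$ is
\begin{itemize}[nosep]
\item \emph{dense} if $|U\cap X|\ge L|N(X)|$;
\item a \emph{cap} if $\kappa(X)>0$ and $N(X)\cap U=\emptyset$;
\item \emph{thin} if $|N(X)|\le7$ and either $\rho(X)\le0$, or else $\rho(X)\le4$, $\kappa(X)>0$, and $\ell\ge3$ on $N(X)$.
\end{itemize}
Deleting the vertices of a face leaves a thin patch. So we can fix a patch $\Delta$ that is minimal under inclusion among those that are dense, caps, or thin. Let $u:=|U\cap\Delta|$. The next three lemmas each use this minimality.

\begin{lem}\label{ball-lem}
If $\ell(x)=6$ and the ball of radius $3$ around $x$ lies in $\Delta$, then this ball is a hexagon.
\end{lem}
\begin{proof}
All vertices within distance $5$ of $x$ are flat. So we can unroll the lattice onto $G$, one ring at a time. This gives a map $\varphi$, defined on the lattice ball of radius $4$, that sends the center to $x$ and sends the link of each point of $H$ bijectively onto the link of its image. The ball in the statement is $\varphi(H)$.

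If it is not an induced copy of $H$, then $\varphi(p)=\varphi(p')$ for some $p\in H$ and some $p'\ne p$ that is in $H$ or adjacent to $H$. Join $p$ to $p'$ by a lattice geodesic in $H$ with at most one bend, followed by one more edge if $p'\notin H$. Its image is a closed walk of length at most $7$ in $\varphi(H)$, with no immediate reversal. Up to its first repeated vertex, this walk traces out a cycle $K$.

Fix a side of $K$, and let $\theta(y)$ be the number of faces on this side at $y\in V(K)$. By Euler's formula, the vertices strictly on this side have $\kappa=6-\sum_{y\in V(K)}(3-\theta(y))$. The summand is at most $2$ where $K$ closes up, at most $1$ at the bend, at most $2$ at the start of the extra edge, and $0$ elsewhere. So both sides have $\kappa\ge1$. The side that avoids $G-\Delta$ therefore has a component with $\kappa>0$. This component has $\rho\le|V(K)|-3\le4$, and $\ell\ge3$ on $K$. So it is a thin patch properly contained in $\Delta$, a contradiction.
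\end{proof}

\begin{lem}\label{size-lem}
Let $X\subseteq\Delta$ with $G-X$ connected. If $|U\cap X|\le u_0$ and $\rho(X)\le3u_0$, then $|X|\le u_0^4$.
\end{lem}
\begin{proof}
Let $X_0:=X$. Let $B_j$ be the set of vertices in $X_j$ with a neighbor outside $X_j$, and let $X_{j+1}:=X_j\setminus B_j$. Each $G-X_j$ is connected. Consider a component $C$ of $G[X_j]$, and let $B:=B_j\cap C$.

If $|C|\ge2$, then by~\eqref{euler-eq} the outer face of $G[C]$ has length $b=\rho(C)+\kappa(C)-3$. The graph $G[C]$ has $3|C|-3-b$ edges, while $G[B]$ is connected and $|B|\le b$. So $\rho(C\setminus B)\le2|B|-b-2\le\rho(C)+\kappa(C)-5$. Including the case $|C|=1$, we get
\[|B|\le\rho(C)+\kappa(C)\qquad\text{and}\qquad\rho(C\setminus B)\le\rho(C)-2+\max\{\kappa(C),0\}.\]
The positive values $\kappa(C)$ sum to at most $n_5(X)\le u_0$. If $j\ge1$ and $B_{j-1}\cap U=\emptyset$, then there are none, since a component with $\kappa(C)>0$ would be a cap properly contained in $\Delta$. This leaves at most $u_0+1$ exceptional values of $j$. So, whenever $X_j\ne\emptyset$,
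\[|B_j|\le\rho(X_j)+u_0\le3u_0+(u_0+1)u_0-2j+u_0.\]
Summing over $j$ gives $|X|\le u_0^4$.
\end{proof}

\begin{lem}\label{separator-lem}
There is a set $T\supseteq V(G)\setminus\Delta$ such that $G[T]$ is connected, $|T\cap U\cap\Delta|\le u/L$, and each component of $G-T$ has at most $u_0$ vertices in $U$.
\end{lem}
\begin{proof}
The \emph{depth} of a vertex is the least number of vertices of $U\cap\Delta$ on a path to it from $G-\Delta$. Extend a spanning tree of $G-\Delta$ to a spanning tree $\mathcal T$ of $G$ whose paths from $G-\Delta$ attain these minima. Let $U_j$ be the set of vertices in $U\cap\Delta$ with depth $j$. Let $k:=12L^2$, and choose $j$ with $1\le j\le k$ and $|U_j|\le u/k$.

The vertices of depth at least $j$ outside $U_j$ form a set $A$, with $N(A)\subseteq U_j$ and $G-A$ connected. Each component $C$ of $G[A]$ is a patch properly contained in $\Delta$, so it is not dense. Also $|N(C)|\ge3$, since $G$ is $3$-connected. Contracting the components gives a planar bipartite graph between them and $U_j$, and hence $\sum_C|N(C)|\le6|U_j|$. Thus at most $6Lu/k=u/(2L)$ vertices of $U\cap\Delta$ have depth greater than $k$.

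Assign each vertex of $U\cap\Delta$ to an incident face, so each face has weight at most $3$. The edges outside $\mathcal T$ form a spanning tree of the dual, with maximum degree at most $3$. Root it at a leaf, and repeatedly cut off a lowest subtree of weight at least $u_0/3$. We cut at most $3u/u_0$ edges, and each resulting subtree has weight at most $u_0$.

Let $T$ consist of $V(G)\setminus\Delta$, together with the paths in $\mathcal T$ from $G-\Delta$ to the ends of the corresponding edges of $G$. The fundamental cycles of these edges lie in $G[T]$. So all faces meeting a given component of $G-T$ are in one subtree, and this component has at most $u_0$ vertices in $U$. Each path has at most one vertex in each set $U_i$. Hence $|T\cap U\cap\Delta|\le6ku/u_0+u/(2L)=u/L$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{collapse-thm}]
First suppose that $\Delta$ is thin but not dense. Now $u<7L$, so $|\Delta|\le M$ by Lemma~\ref{size-lem}, and $\Delta$ is critical. If $\rho(\Delta)\le0$, then this contradicts Theorem~\ref{density-thm}. Otherwise it contradicts Corollary~\ref{patch-cor}(2).

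So $\Delta$ is dense or a cap, and $u>0$. Let $p:=|N(\Delta)|$ if $\Delta$ is dense, and otherwise let $p:=0$. Thus $|N(\Delta)\cap U|\le p\le u/L$. Let $t$ be the number of edges between $\Delta$ and $N(\Delta)\cap U$. We have
\begin{equation}\label{boundary-eq}
t-\kappa(\Delta)\le6p.
\end{equation}
This is clear for a cap. For a dense patch, it holds because $\sum_{v\in\Delta}h(v)-\kappa(\Delta)=2\rho(\Delta)$.

Next we compare $u$ with $n_5(\Delta)$. The degrees of the defects in $\Delta$ sum to at most $12n_5(\Delta)-7\kappa(\Delta)$. Each vertex of $U\cap\Delta$ is a defect, or is reached from an edge at a defect in $\Delta$, or from one of the $t$ edges, by at most $8$ more steps through $6$-vertices. By~\eqref{boundary-eq},
\begin{equation}\label{mass-eq}
u\le5^9\bigl(12n_5(\Delta)-7\kappa(\Delta)+t\bigr)\le5^{12}\bigl(n_5(\Delta)+p\bigr).
\end{equation}

Take $T$ from Lemma~\ref{separator-lem}, and let $S:=T\cap U\cap(\Delta\cup N(\Delta))$. So $|S|\le2u/L$. For each component $K$ of $G[U]-T$, its \emph{filling} is the complement of the component of $G-K$ that contains $T$. Each filling is a patch disjoint from $T$, and any two are nested or disjoint. Let $X_1,\ldots,X_s$ be the maximal fillings, arising from $K_1,\ldots,K_s$. They cover $U\setminus T$.

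Each $X_i$ has at most $u_0$ vertices in $U$, and its vertices with outside neighbors all lie in $K_i$. Removing these leaves a set to which Lemma~\ref{size-lem} applies. So $|X_i|\le u_0^4+u_0\le M$, and $X_i$ is critical. We equip $X_i$ with all balls of radius $3$ that it contains whose centers $x$ have $\ell(x)=6$. By Lemma~\ref{ball-lem}, these are hexagons. None is adjacent to a $5$-vertex.

Consider an edge $vy$ with $v\in X_i$ outside the zone and $y\notin X_i$. Since $v\in K_i$, either $y\in S$ or $y\notin U$. Edges of the first kind number at most $t+\sum_{y\in S\cap\Delta}d(y)$ in total.

For an edge of the second kind, $\ell(v)=9$. So $v$ is in a ball of radius $3$ whose center has $\ell=6$, and this ball lies in $U$. If it avoided $S$, then it would lie in $K_i$, and $v$ would be in the zone. So $v$ is joined to $S$ by a path of length at most $6$ consisting of $6$-vertices. Hence edges of the second kind number at most $6\cdot7^6|S|$.

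Every defect in $\Delta$ lies in $S$ or in some $X_i$. So summing Corollary~\ref{patch-cor}(1) over all $i$ gives
\begin{align*}
\frac{n_5(\Delta)-|S|}{336}
&\le-\kappa(\Delta)+\sum_{y\in S\cap\Delta}\bigl(6-d(y)\bigr)+t+\sum_{y\in S\cap\Delta}d(y)+6\cdot7^6|S|\\
&\le6p+6(7^6+1)|S|\le1.5\cdot10^6\,u/L.
\end{align*}
Thus $n_5(\Delta)+p\le6\cdot10^8\,u/L$. By~\eqref{mass-eq}, we get $u\le5^{12}\cdot6\cdot10^8\,u/L<u$. This contradiction proves Theorem~\ref{collapse-thm}, and with it Theorem~\ref{main-thm}.
\end{proof}

\end{document}
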